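# Projectors separating spectra for $L^2$ on reductive symmetric spaces

Claude

*Autonomous unpublished manuscript*

*The spectrum of $L^2$ on a pseudo-Riemannian symmetric space $G/H$ consists of finitely many series. For every linear reductive $G$ and every symmetric subgroup $H$, we express the orthogonal projector to each series as a finite sum of explicit integrals. They are built from horospherical transforms, invariant differential operators and one-dimensional Cauchy integrals. The main step is a proof that the horospherical transform becomes square integrable after one applies an explicit factor of the Weyl dimension polynomial.*

## 1. Formulas for the projectors

**1.1. The problem.** Let $G$ be the group of real points of a connected reductive algebraic group, $\sigma$ an algebraic involution of $G$, and $H$ an open subgroup of $G^\sigma$. Put $X=G/H$, with base point $x_0$. A reductive group $G_1$ is a space of this kind, with $G=G_1\times G_1$.

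The Plancherel decomposition of $L^2(X)$ consists of finitely many series $\mathcal S$. So the identity operator is a sum of orthogonal projectors $\Pi_{\mathcal S}$. Gelfand and Gindikin [GG] asked for an explicit description of this splitting.

**1.2. Known results.** a) The group $\mathrm{SL}(2,\mathbb R)$ was treated in [GG]. Hyperboloids were treated by Gindikin [Gi] and Molchanov [Mo].

b) Hardy spaces split off the holomorphic series [Ol] and, for some spaces, a part of the most continuous series [GKO].

c) Neretin found all the projectors for $\mathrm U(p,q)$ [N1] and for $\mathrm{GL}(n,\mathbb C)/\mathrm{GL}(n,\mathbb R)$ [N2]. He summed explicit characters or spherical distributions against the Plancherel measure. As he notes in [N2], this route is not available for general $X$.

d) The general Plancherel formula is due to Delorme [D] and to van den Ban and Schlichtkrull [BS]. It represents $\Pi_{\mathcal S}$ by an infinite sum over the discrete series of Levi factors.

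**1.3. Purpose of the paper.** Theorem 1 gives a finite formula for every $\Pi_{\mathcal S}$ on every $X$ as above. No characters, spherical distributions or discrete series occur in it. It uses integrals over horospheres where [N1] uses integrals over conjugacy classes. Nonlinear covering groups are not considered.

**1.4. Parabolic subgroups and series.** Let $\theta$ be a Cartan involution commuting with $\sigma$, and let $K=G^\theta$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak s=\mathfrak h\oplus\mathfrak q$ for the eigenspace decompositions. Let $\langle\cdot,\cdot\rangle$ be a $\sigma$- and $\theta$-invariant trace form of a faithful algebraic representation. Fix a maximal abelian subspace $\mathfrak a_0\subset\mathfrak s\cap\mathfrak q$.

Parabolic subgroups denoted by $P,Q$ are always $\sigma\theta$-stable and contain $\exp\mathfrak a_0$. Write $P=L_PN_P$ with $L_P=P\cap\theta P$. Let $\mathfrak a_P$ be the part of the center of $\mathfrak l_P$ lying in $\mathfrak a_0$. Then $L_P=M_P\times A_P$ with $\mathfrak m_P\perp\mathfrak a_P$. Put
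$$H_P=(L_P\cap H)_0,\qquad Y_P=M_P/H_P ,$$
where the subscript $0$ on a group denotes the identity component. Let $\rho_P$ be the half-sum of the roots of $\mathfrak n_P$. Let $\mathcal C_P\subset\mathfrak a_P^*$ be the open cone of vectors having positive inner product with these roots. We often omit the index $P$.

We call $P$ *cuspidal* if $\mathfrak l\cap\mathfrak q$ has a Cartan subspace $\mathfrak j=\mathfrak t\oplus\mathfrak a$ with $\mathfrak t\subset\mathfrak k$. A *series* $\mathcal S$ is a class of cuspidal subgroups whose spaces $\mathfrak a_P$ are $K$-conjugate. The image of $\Pi_{\mathcal S}$ is the part of $L^2(X)$ induced from the discrete series of the spaces $Y_P$, $P\in\mathcal S$.

For $Q\subset P$, let $n(P,Q)$ be the number of subgroups $Q'\subset P$ with $L_{Q'}=L_Q$. We also need the finite index of normalizers
$$e(P)=[N_{K\cap H}(\mathfrak a_0):N_{K\cap H_P}(\mathfrak a_0)].$$

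**1.5. The horospherical transform.** The Euclidean form $-\langle\cdot,\theta\,\cdot\rangle$ determines Haar measures on $N$, $\bar N=\theta N$ and $A$. Fix an invariant measure $dx$ on $X$. The map $(n,a,y)\mapsto nayx_0$ is a finite covering of the open orbit $Px_0$. We normalize $dy$ on $Y$ so that locally $dx=a^{-2\rho}\,dn\,da\,dy$. We give $K$ the total mass $\int_{\bar N}a(\bar n)^{-2\rho}d\bar n$, where $g\in KMa(g)N$.

For $f\in C_c^\infty(X)$ define a function on $K\times A\times Y$ by
$$R_Pf(k,a,y)=a^{-\rho}\int_N f(knayx_0)\,dn .$$
Transforms of this kind are studied in [Ku].

Suppose that $\epsilon\in K$ and that $\sigma(\epsilon)\epsilon^{-1}$ is central in $L$. Let $\epsilon R_Pf$ denote the same integral with $\epsilon x_0$ in place of $x_0$. We extend this notation linearly to combinations of such elements. The involution attached to the base point $\epsilon x_0$ commutes with $\theta$ and agrees with $\sigma$ on $L$. So everything proved for $R_P$ also holds for $\epsilon R_P$.

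The Mellin transform of a function $\Phi$ on $K\times A\times Y$ is
$$\Phi^\wedge(\nu)=\int_A a^{-\nu}\,\Phi(\cdot,a,\cdot)\,da .$$
On each contour $\operatorname{Re}\nu=\mathrm{const}$ we use the measure $d\nu$ dual to $da$.

**1.6. Two differential operators.** Let $P$ be cuspidal, and let $\mathfrak z$ be the centralizer of $\mathfrak j$ in $\mathfrak g$. Choose a $\theta$-stable Cartan subalgebra $\mathfrak c'$ of $\mathfrak z\cap\mathfrak h$ whose split part $\mathfrak a'$ is maximal. Then $\mathfrak c=\mathfrak j\oplus\mathfrak c'$ is a Cartan subalgebra of $\mathfrak g$. Let $\rho_{\mathfrak z}$ be the half-sum of the positive roots of $\mathfrak z$, for an order compatible with an order on $\mathfrak a'$. Put $\rho'=\rho_{\mathfrak z}|_{\mathfrak a'}$.

The letter $\beta$ denotes roots of $\mathfrak c$. The letter $\alpha$ denotes indivisible roots of $\mathfrak j$, with multiplicities $m_\alpha$ and $m_{2\alpha}$. We write $\beta\in\mathfrak n$ or $\alpha\in\mathfrak n$ if the root occurs in $\mathfrak n_{\mathbb C}$, and we put $\lambda_\alpha=\langle\lambda,\alpha\rangle/\langle\alpha,\alpha\rangle$. Set
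$$k'_\alpha=\tfrac12m_\alpha+1,\qquad k''_\alpha=\tfrac12m_\alpha+m_{2\alpha},$$
and consider the two progressions
$$k'_\alpha-2,\ k'_\alpha-4,\ \dots\qquad\text{and}\qquad k''_\alpha-2,\ k''_\alpha-4,\ \dots\tag{1.1}$$
Let $h_\alpha(x)=\prod(x-c)$, the product being over their positive terms, with repetitions. Let $o_\alpha$ be the number of zero terms.

The dimension formula for compact symmetric spaces of rank one (see [GiG]) states that, for $\lambda\in\mathfrak j_{\mathbb C}^*$,
$$\prod_{\beta|_{\mathfrak j}\in\{\alpha,2\alpha\}}\langle\lambda+\rho_{\mathfrak z},\beta\rangle=\mathrm{const}\cdot\lambda_\alpha^{\,1+o_\alpha}\,h_\alpha(\lambda_\alpha)\,h_\alpha(-\lambda_\alpha).$$
So the formulas
$$B_P^-(\lambda)=\prod_{\alpha\in\mathfrak n}h_\alpha(\lambda_\alpha),\qquad B_P^+(\lambda)\,B_P^-(-\lambda)=\prod_{\beta\in\mathfrak n}\frac{\langle\lambda+\rho_{\mathfrak z},\beta\rangle}{2\pi i}\tag{1.2}$$
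define two polynomials, and $B^+_P$ is proportional to $B_P^-\prod_{\alpha\in\mathfrak n}\lambda_\alpha^{1+o_\alpha}$.

Both polynomials are invariant under the Weyl group of $(\mathfrak l,\mathfrak j)$. Through the Harish-Chandra isomorphism we regard them as invariant differential operators on $L/H_P=A\times Y$. The derivative along $Z\in\mathfrak a$ corresponds to $\lambda(Z)$.

**1.7. Multipliers.** A root $\beta$ is *real* if it vanishes on $\mathfrak c\cap\mathfrak k$. Its coroot $\beta^\vee$ then lies in $\mathfrak a\oplus\mathfrak a'$. Put
$$\epsilon_\beta=\exp(\pi i\beta^\vee),\qquad r_\beta=\tfrac12\sum\beta'(\beta^\vee),\qquad c_\beta=r_\beta+\rho'(\beta^\vee)\in\tfrac12\mathbb Z .$$
The sum is over the roots $\beta'$ whose restriction to $\mathfrak a\oplus\mathfrak a'$ is a positive multiple of that of $\beta$. The $\epsilon_\beta$ are commuting elements of $K\cap M$ of square $1$. The element $\sigma(\epsilon_\beta)\epsilon_\beta^{-1}\in\exp i\mathfrak a$ is central in $L$, so $\epsilon_\beta$ acts on $Y$ by right translation.

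For $Q\subset P$ with $Q$ cuspidal, put
$$\tau^P_Q(\nu)=\prod_\beta\, i\,\frac{\epsilon_\beta+\cos\pi\bigl(\nu(\beta^\vee)+c_\beta\bigr)}{\sin\pi\bigl(\nu(\beta^\vee)+c_\beta\bigr)}.\tag{1.3}$$
The product is over the real roots of $\mathfrak c_Q$ in $\mathfrak n_Q\cap\mathfrak l_P$, and $\nu$ is extended by zero on $\mathfrak h$. This function takes values in the group algebra of $K$.

**1.8. The formula.** Let $\tau$ be a product of multipliers (1.3) along a chain ending at $P$, as in (1.5) below. Let $\eta\in\mathcal C_P$ be small. Put
$$J_P[\tau](f,g)=\frac1{e(P)}\int\limits_{\operatorname{Re}\nu=-\eta}\Bigl((B_P^+\,\tau(\nu)R_Pf)^\wedge(\nu),\ (B_P^-R_Pg)^\wedge(-\bar\nu)\Bigr)_{L^2(K\times Y_P)}d\nu.\tag{1.4}$$
For $P=G$ and $\tau=1$ this is just $(f,g)_{L^2(X)}$.

**Theorem 1.** *For every series $\mathcal S$ and all $f,g\in C_c^\infty(X)$,*
$$(\Pi_{\mathcal S}f,g)=\sum_{\substack{P_0\supsetneq P_1\supsetneq\dots\supsetneq P_s\\ P_0\in\mathcal S}}\frac{(-1)^s\;J_{P_s}\bigl[\tau^{P_{s-1}}_{P_s}\cdots\tau^{P_0}_{P_1}\,\tau^G_{P_0}\bigr](f,g)}{n(G,P_0)\,n(P_0,P_1)\cdots n(P_{s-1},P_s)} .\tag{1.5}$$
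*The sum is over the finitely many chains of cuspidal subgroups, with $s\ge0$. Each integral converges absolutely and does not depend on the small vector $\eta$.*

The projection of $\mathcal C_{P_s}$ to $\mathfrak a_{P_j}^*$ lies in $\mathcal C_{P_j}$, since it is the average over the Weyl group of $(\mathfrak l_{P_j},\mathfrak a_0)$. Hence $0<\eta(\beta^\vee)<\frac12$ for all the roots involved, and $\tau$ is bounded on the contour. Convergence therefore follows from the next theorem.

**Theorem 2.** *There is $c_0>0$ with the following property. For cuspidal $P$, the map $f\mapsto a^{-\xi}B_P^\pm R_Pf$ is continuous from $C_c^\infty(X)$ to $L^2(K\times A\times Y)$, provided that $\operatorname{dist}(\xi,\mathcal C_P)<c_0$ for $B^+_P$, and $\xi\in\mathcal C_P$ for $B_P^-$.*

**Remark.** For a hyperboloid, $Rf=a^{\rho-1}u(1/a)$ with $u$ smooth. Here $B^-$ removes the growing terms of the Taylor expansion, and $B^+$ removes the constant term as well. A differential operator is used for a similar purpose on hyperbolic spaces in [AF].

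**Remark.** On our contour, a factor of (1.3) is the Mellin symbol of the Cauchy integral
$$\Phi(l)\mapsto\frac i\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\Phi\bigl(l\,\beta^\vee(x)\bigr)\,x^{1-\lceil c_\beta\rceil}\,|x|^{c_\beta-1}\frac{dx}{1-x}$$
along the one-parameter subgroup $\beta^\vee:\mathbb R^\times\to L$. This follows from Euler's integrals for $\pi\cot\pi z$ and $\pi/\sin\pi z$. These integrals correspond to the kernel $\coth(t/2)\delta(\theta)+\tanh(t/2)\delta(\theta-\pi)$ of [N1], which is $(x+1)/(x-1)$ at $x=\pm e^t$.

**1.9. Structure of the paper.** Section 2 collects known results. In Section 3 we locate the poles of the Fourier transform and factor the Plancherel density. The theorems are proved in Section 4. Section 5 returns to pseudounitary groups.

## 2. The Plancherel formula and other preliminaries

In Sections 2 and 3 the subgroup $P$ is cuspidal.

**2.1. Elementary estimates.** For $x=gx_0$ consider the bilinear form $\langle\mathrm{Ad}(g^{-1})\,\cdot,\ \sigma\mathrm{Ad}(g^{-1})\,\cdot\rangle$ on $\mathfrak n$. Let $\Delta(x)$ be the square of its determinant, normalized by $\Delta(x_0)=1$. It is a polynomial on $X_{\mathbb C}=G_{\mathbb C}/G_{\mathbb C}^\sigma$, and $\Delta(nayx_0)=a^{-8\rho}$. The set $\{\Delta\ne0\}$ is the open $P_{\mathbb C}$-orbit $N_{\mathbb C}\times L_{\mathbb C}/L_{\mathbb C}^\sigma$. In particular, $\Delta$ vanishes on the boundary of $Px_0$.

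On a compact subset of $X$ two bounds hold.

(i) Each regular function on $\{\Delta\neq0\}$ is $O(\Delta^{-r})$ for some $r$.

(ii) The function $a^{-\xi}$ is bounded for $\xi\in\overline{\mathcal C}$. Indeed, for rational $\xi$ some power of it is the modulus of a $P$-semi-invariant polynomial, by the Cartan–Helgason theorem.

Let $D$ be an algebraic differential operator on $A\times Y$. Apply (i) to its coefficients and to the coordinates of $n$ and $y$. We find that $DRf(k,a,\cdot)$ has compact support of volume $O(\Delta^{-r})$ and is $O(\Delta^{-r})$, with $r$ depending only on $D$. Together with (ii), this gives a vector $\xi_D$ such that
$$a^{-\xi}DRf\in L^1\cap L^2\qquad\text{for }\xi\in\xi_D+\mathcal C,\tag{2.1}$$
continuously in $f$.

For a function $\Phi$ on $A\times Y$ put $\Phi^\natural(x)=\sum a^\rho\Phi(a,y)$, summing over all ways of writing $x=nayx_0$. Then
$$\int_Xf\,\Phi^\natural\,dx=\int Rf(1,a,y)\,\Phi(a,y)\,da\,dy .$$
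A function $u$ on a symmetric space has *type* $\lambda$ if ${}^tDu=D(\lambda)u$ for all invariant differential operators $D$. If $\Phi$ has type $\lambda$, then so does $\Phi^\natural$ on $Px_0$.

**2.2. The Plancherel formula.** The invariant differential operators on $Y$ commute with the right translations by the $\epsilon_\beta$, because $\epsilon_\beta\in\exp(\mathfrak a_{\mathbb C})\exp(\mathfrak a'_{\mathbb C})$. Decompose the discrete part of $L^2(Y)$ orthogonally into irreducible subspaces $V$ on which all these operators are scalar.

By [OM], the type $\Lambda=\Lambda_V$ belongs to a fixed lattice of rational vectors in $i\mathfrak t^*$ and is regular for the roots of $(\mathfrak l,\mathfrak j)$. The $K\cap M$-finite functions $\varphi\in V$ are bounded [B]. Put
$$\varphi_\nu=(a^{-\nu}\varphi)^\natural .$$
By (ii), this function is locally bounded for $\operatorname{Re}\nu\in\rho+\mathcal C$. By (i), it has any prescribed number of continuous derivatives when $\operatorname{Re}\nu$ is deep in $\mathcal C$. As a distribution it continues meromorphically in $\nu$ (see [CD], or Lemma 2 below).

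For $K$-finite $f$, let $f_{P,V}(\nu)$ be the meromorphic continuation of the projection of $(R_Pf)^\wedge(\nu)$ to $L^2(K)\otimes\overline V$. It takes values in a finite-dimensional space. Its coordinates have the form $\int f'\varphi_\nu\,dx$, with $f'$ in the span of the $K$-translates of $f$.

Let $\mu_P(V,\nu)^{-1}$ be the scalar by which the product of the standard intertwining operators $P\to\bar P\to P$ acts on $\mathrm{Ind}_P^G(V\otimes e^\nu)$. The Plancherel theorem [D], [BS] states that, for $K$-finite $f,g\in C_c^\infty(X)$,
$$(\Pi_{\mathcal S}f,g)=\sum_{P\in\mathcal S}\frac1{n(G,P)\,e(P)}\sum_V\int_{i\mathfrak a^*}\mu_P(V,\nu)\,\bigl(f_{P,V}(\nu),g_{P,V}(\nu)\bigr)\,d\nu .\tag{2.2}$$

Here is the translation from the form given in [BS].

- The normalized Fourier transform used there is $f_{P,V}$ composed with the inverse of a standard intertwining operator (Part II, §11). This produces $\mu_P$.
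- With our measures, $dx$ and the invariant measure on $G/H_PN$ both equal $a^{2\rho}d\bar n\,da\,dy$ on the open $\bar P$-orbit. So they agree at infinity along $A$, and $\nu$ is integrated with weight $1$ over a fundamental domain of the Weyl group of $\mathfrak a$.
- In [BS] one fixes a parabolic subgroup with given $\mathfrak a$ and sums over its open orbits. Averaging over this choice gives the weight $1/n(G,P)$ to each $K\cap H$-conjugacy class in $\mathcal S$.
- The number $e(P)$ is the size of this class times the degree of the covering $Y\to M/M\cap H$.

The same formula applies to $Y_P$ and the subgroups $Q\subset P$. The weights are then $e(P)/(n(P,Q)e(Q))$, and we denote the densities by $\mu_Q^P$. Our measures are compatible with taking horospherical transforms in stages.

**2.3. Harish-Chandra's formula.** In this subsection take any $\theta$-stable Cartan subalgebra of $\mathfrak l$, with split part $\mathfrak a\oplus\mathfrak a'$. Let $M'A'$ be the centralizer of $\mathfrak a'$ in $M$, and let $\delta$ be a discrete series representation of $M'$. Let $W$ be an irreducible constituent of the representation of $M$ parabolically induced from $\delta\otimes e^{\nu'}$, and let $\chi$ be its infinitesimal character. Then ([HC]; see also [Kn], Ch. XIV)
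$$\mu_P(W,\nu)=\prod_{\beta\in\mathfrak n}\frac{\langle\chi+\nu,\beta\rangle}{2\pi i}\cdot\prod_{\beta\in\mathfrak n\ \mathrm{real}}i\,\frac{\delta(\epsilon_\beta)+\cos\pi z_\beta}{\sin\pi z_\beta},\qquad z_\beta=(\nu+\nu')(\beta^\vee)+r_\beta .\tag{2.3}$$
The constant corresponds to our Euclidean measures on $N$ and $\bar N$. It can be read off from the Laplace asymptotics of the Gindikin–Karpelevich integral. We call the second product the *periodic factor* of $W$.

**2.4. The Poisson transform.** Let $X^d=G^d/K^d$ be the noncompact Riemannian real form of $X_{\mathbb C}$ through the base point. We identify analytic germs on $X$ and on $X^d$ by holomorphic continuation. The space $\mathfrak j_{\mathbb R}=i\mathfrak t\oplus\mathfrak a$ is a Cartan subspace for $X^d$.

A positive system $\Sigma^+$ of roots of $\mathfrak j$ determines an Iwasawa decomposition and the function $E_\lambda(n\exp Z\cdot x_0)=e^{(\rho_{\Sigma^+}-\lambda)(Z)}$. Let $I(\lambda)$ be the spherical principal series of $G^d$, realized in distributions on the flag manifold. It is in duality with $I(-\lambda)$. The Poisson transform
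$$\mathcal P_\lambda v(x)=\int_{K^d}E_\lambda(k^{-1}x)\,v(k)\,dk$$
maps $I(\lambda)$ to functions of type $\lambda$. We use the theorem of Kostant and Helgason [He]:

**(P)** The map $\mathcal P_\lambda$ is injective, and bijective on $K^d$-finite vectors, outside a locally finite union of hyperplanes $\lambda_\alpha=c$ with $\alpha\in\Sigma^+$ and $c>0$.

**2.5. Discrete series.** Let $Y_0=M_0/H_P$, and let $Y^d$ be its Riemannian form. Let $H^d\subset M^d$ be the connected subgroup with complexified Lie algebra $(\mathfrak k\cap\mathfrak m)_{\mathbb C}$. We need three facts.

**(D1)** [FJ] Continuation of germs identifies $K\cap M_0$-finite eigenfunctions on $Y_0$ with those $H^d$-finite eigenfunctions on $Y^d$ for which the action of $\mathfrak k\cap\mathfrak m$ integrates to $K\cap M_0$.

**(D2)** [OM] Let $\Lambda\in i\mathfrak t^*$ be regular, and take as positive the roots of $(\mathfrak l,\mathfrak j)$ with $\Lambda_\alpha<0$. A $K\cap M_0$-finite function of type $\Lambda$ lies in $L^2(Y_0)$ if and only if it is the Poisson transform of a distribution supported on closed $H^d$-orbits.

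**(D3)** Let $\Lambda$ be far from the walls, and let $V_0\subset L^2(Y_0)$ be irreducible of type $\Lambda$. Its lowest $K\cap M_0$-type has a highest weight $\kappa\in i\mathfrak t^*$ far from the walls, and the highest vector does not vanish at the base point [FJ], [OM]. Moreover, $V_0$ is a quotient of the representation induced from $\delta_0\otimes e^{\rho'}$. Here $\mathfrak a'$ and $\rho'$ are as in 1.6, and $\delta_0$ is a discrete series representation of $M'\cap M_0$ whose lowest $K$-type has highest weight $\kappa$. See [S], or [V] together with [VZ], Theorem 6.16.

## 3. Shifts of the parameter

We tensor with finite-dimensional representations, as in the translation principle [Z] and the functional equations of [VW] and [CD]. The additional point is an exact control of the denominators.

**3.1. The shift operator.** Let $F$ be an irreducible module of polynomials on $X_{\mathbb C}$. Let $\omega\in\mathfrak j_{\mathbb R}^*$ be an extreme weight of $F$, and assume that all $\omega_\alpha$ are even. Every rational vector has a positive multiple of this kind.

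Let $p_i$ be a basis of $F$. Choose polynomials $p_i^*$ so that the kernel $\sum p_i^*(x)p_i(x')$ is invariant and equals $1$ on the diagonal. Then $p_0=\sum p_i^*(x_0)p_i$ is the spherical function in $F$.

Normalize the Casimir operator $\Omega$ so that its eigenvalue on functions of type $\lambda$ is $\Omega(\lambda)=\langle\lambda,\lambda\rangle$. Put
$$\mathrm{pr}_\lambda=\prod_{\omega'\ne\omega}\frac{\Omega-\Omega(\lambda+\omega')}{\Omega(\lambda+\omega)-\Omega(\lambda+\omega')},$$
where $\omega'$ runs over the distinct $\mathfrak j$-weights of $F$.

The module $F\otimes I(\lambda)$ consists of sections of a homogeneous vector bundle. This bundle is filtered by subbundles whose quotients give principal series with parameters $\lambda+\omega'$. For generic $\lambda$ the filtration of the module splits, and only spherical summands admit nonzero maps to $C^\infty(X^d)$. So $p\,\mathcal P_\lambda v$ is a sum of functions of types $\lambda+\omega'$, and $\mathrm{pr}_\lambda$ selects the one of type $\lambda+\omega$.

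The operators $\sum p_i^*\Omega^jp_i$ are invariant. Therefore
$$\sum_ip_i^*\,\mathrm{pr}_\lambda(p_iu)=\gamma(\lambda)\,u\tag{3.1}$$
for every $u$ of type $\lambda$, with a rational function $\gamma$.

Take $u$ spherical and evaluate at $x_0$. We see that $\gamma(\lambda)$ is the coefficient of the spherical function of type $\lambda+\omega$ in $p_0u$. Let $C$ be a Weyl chamber with $\omega\in\overline C$. Comparing leading asymptotics for $\lambda\in C$ gives $\gamma(\lambda)=\mathrm{const}\cdot c(\lambda)/c(\lambda+\omega)$, where $c$ is the Harish-Chandra $c$-function for $C$. By the Gindikin–Karpelevich formula,
$$\gamma(\lambda)=\mathrm{const}\prod_{\alpha>0\text{ on }C}\frac{\bigl(\frac{\lambda_\alpha+k'_\alpha}2\bigr)_{\omega_\alpha/2}\,\bigl(\frac{\lambda_\alpha+k''_\alpha}2\bigr)_{\omega_\alpha/2}}{(\lambda_\alpha)_{\omega_\alpha}},\tag{3.2}$$
where $(x)_n=x(x+1)\cdots(x+n-1)$ and the constant is nonzero.

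For generic $\lambda$ there is, up to a scalar, exactly one intertwining operator
$$T(\lambda):F\otimes I(\lambda)\to I(\lambda+\omega).$$
It is a polynomial in $\Omega$, which maps into a term of the filtration, followed by a bundle map. Normalize it by $\langle T(\lambda)(p_0\otimes1),1\rangle=1$. This is possible because the intertwining operator $p\otimes v\mapsto\mathcal P_{\lambda+\omega}^{-1}\mathrm{pr}_\lambda(p\,\mathcal P_\lambda v)$ has this matrix element equal to $\gamma(\lambda)$.

Thus $T(\lambda)$ is a *differential* operator whose coefficients are rational in $\lambda$, and
$$\mathcal P_{\lambda+\omega}T(\lambda)(p\otimes v)=\gamma(\lambda)^{-1}\mathrm{pr}_\lambda(p\,\mathcal P_\lambda v).\tag{3.3}$$
By (3.1),
$$\mathcal P_\lambda v=\sum_ip_i^*\,\mathcal P_{\lambda+\omega}T(\lambda)(p_i\otimes v).\tag{3.4}$$

**Lemma 1.** *The poles of $T$ lie on real affine hyperplanes. If $\omega\in C$, then*
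$$T(\lambda)\prod_{\alpha\in\Sigma^+,\ \alpha>0\text{ on }C}\lambda_\alpha^{o_\alpha}\,h_\alpha(\lambda_\alpha)$$
*is regular at every point $\lambda_0\in\overline C$.*

**Proof.** Suppose that $\mathcal P_{\lambda+\omega}$ is injective at generic points of an irreducible hypersurface. By (3.3), the order of the pole of $T$ along it is at most that of $\gamma^{-1}\mathrm{pr}_\lambda$. With (P), this gives the first assertion.

Put $\lambda^*=-\lambda-\omega$. Both $T(\lambda)$ and $T(\lambda^*)$ define invariant trilinear forms on $F\times I(\lambda)\times I(\lambda^*)$, and both take the value $1$ on the spherical vectors. By uniqueness the forms coincide. So $T(\lambda)$ and $T(\lambda^*)$ have the same poles, with the same orders.

Let $Z$ be a hyperplane through $\lambda_0$.

*Case 1: $Z=\{\lambda_\alpha=c\}$, where $\alpha\in\Sigma^+$ is negative on $C$.* Then $c\le0$ and $\omega_\alpha<0$, so $\mathcal P_{\lambda+\omega}$ is generically injective on $Z$. By (3.2), $\gamma^{-1}$ is regular at $\lambda_0$ and vanishes on the root hyperplanes. The denominators of $\mathrm{pr}_\lambda$ are
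$$2\langle\lambda,\omega-\omega'\rangle+\bigl(|\omega|^2-|\omega'|^2\bigr),$$
and both terms are nonnegative at $\lambda_0$. So a denominator vanishes identically on $Z$ only if $c=0$ and $\omega'$ is the reflection of $\omega$ in $Z$. This simple zero is cancelled by $\gamma^{-1}$. Hence $T$ has no pole along $Z$.

*Case 2: any other $Z$.* We apply (3.3) at $\lambda^*$. The transform $\mathcal P_{\lambda^*+\omega}=\mathcal P_{-\lambda}$ is generically injective on $Z$, since its exceptional hyperplanes through $\lambda_0$ belong to Case 1. The denominators of $\mathrm{pr}_{\lambda^*}$ are
$$-2\langle\lambda,\omega-\omega'\rangle-|\omega-\omega'|^2,$$
which are negative at $\lambda_0$. Finally, (3.2) gives
$$\gamma(\lambda^*)^{-1}=\mathrm{const}\prod_{\alpha>0\text{ on }C}\frac{(\lambda_\alpha+1)_{\omega_\alpha}}{\prod_{j=1}^{\omega_\alpha/2}(\lambda_\alpha-k'_\alpha+2j)(\lambda_\alpha-k''_\alpha+2j)} .$$
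So a pole requires $Z=\{\lambda_\alpha=c\}$ with $\alpha$ positive on $C$, and then $c\ge0$. Its order is at most the number of occurrences of $c$ in (1.1). Since we are not in Case 1, we have $\alpha\in\Sigma^+$. $\square$

**3.2. A Bernstein identity.** The next lemma does not give sharp denominators, but it is uniform in all parameters.

**Lemma 2.** *There are an algebraic differential operator $D$ on $X$ and an invariant differential operator $b$ on $A\times Y$ such that*
$$b\,Rf(1,\cdot,\cdot)=\Delta\cdot R({}^tDf)(1,\cdot,\cdot).$$
*Up to a nonzero constant, $b(\lambda)$ is a product of rational affine forms $\langle\lambda,\zeta\rangle+c$, where each $\zeta|_{\mathfrak a}$ is a nonempty sum of roots of $\mathfrak n$.*

**Proof.** Take $\omega=8\rho$, so that $F$ is generated by $\Delta$. Extend $\Omega(\cdot)$ to $\mathfrak c_{\mathbb C}^*$ by $\Omega(\kappa)=\langle\kappa,\kappa+2\rho_{\mathfrak z}\rangle$. Write
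$$\prod_\kappa\bigl(\Omega-\Omega(\lambda+\kappa)\bigr)=\sum_j\Omega^jz_j(\lambda),$$
where $\kappa$ runs over the $\mathfrak c$-weights of $F/\mathbb C\Delta$, with multiplicity. As functions of $\lambda+\rho_{\mathfrak z}$, the coefficients are invariant under the Weyl group of $(\mathfrak l,\mathfrak c)$. So they define central elements $z_j\in U(\mathfrak l)$ that act on $E_\lambda$ by $z_j(\lambda)$.

The module $F\otimes\bigl(U(\mathfrak g)/U(\mathfrak g)\mathfrak n\bigr)$ is induced from the $\mathfrak p$-module $F\otimes U(\mathfrak l)$. Filter $F$ by $\mathfrak p$-submodules, starting with $\mathbb C\Delta$, so that $\mathfrak n$ kills the quotients. By Kostant's identity [Ko], the product of the factors belonging to the weights of one quotient annihilates the corresponding induced module. Hence the whole product maps into the first term of the filtration, which is generated by $\Delta\otimes1$.

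So there are $U_i\in U(\mathfrak g)$ such that
$$\sum_j\Omega^j(p_i\cdot z_ju)=U_i(\Delta u)\tag{3.5}$$
for every $N$-invariant function $u$. Put $D=\sum p_i^*U_i$. Since $\sum_i p_i^*\Omega^jp_i$ is invariant and $z_j$ is central, $D(\Delta\Phi^\natural)=({}^tb\,\Phi)^\natural$ for an invariant operator $b$. Taking $\Phi\in C_c^\infty$ and transposing gives the asserted identity.

To compute $b$, put $u=E_\lambda$. The right side of (3.5) then has type $\lambda+\omega$. So (3.1) gives
$$b(\lambda)=\gamma(\lambda)\prod_\kappa\bigl(\Omega(\lambda+\omega)-\Omega(\lambda+\kappa)\bigr).$$
Only roots of $\mathfrak n$ contribute to (3.2), and each $(\omega-\kappa)|_{\mathfrak a}$ is a nonempty sum of such roots. $\square$

Put $b_r(\lambda)=\prod_{j=0}^{r-1}b(\lambda+8j\rho)$. Iteration gives
$$b_rRf(1,\cdot,\cdot)=\Delta^rR({}^tD^rf)(1,\cdot,\cdot),\qquad b_r(\Lambda+\nu)\,\varphi_\nu=D^r\varphi_{\nu+8r\rho}.\tag{3.6}$$

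We also use a standard division inequality. Let $q$ be a polynomial with top homogeneous part $q^{\rm top}$, and let $u$ be holomorphic. Then
$$|q^{\rm top}(w)|^2\,\|u(\nu)\|^2\le\frac1{2\pi}\int_0^{2\pi}\|(qu)(\nu+e^{it}w)\|^2\,dt .\tag{3.7}$$
To see this, factor $q(\nu+zw)$, replace each factor $z-z_j$ by $1-\bar z_jz$, and use subharmonicity.

By (3.6), $b_r(\Lambda+\nu)f_{P,V}(\nu)$ is bounded in a tube with compact base when $r$ is large. Replacing $f$ by $\Omega^jf$ shows that it decreases rapidly there. By (3.7), rapid decrease persists in smaller tubes if $b_r$ is replaced by any polynomial that removes the poles.

**3.3. Poles in the positive chamber.**

**Lemma 3.** *Let $\varphi\in V$ be $K\cap M$-finite. Then $B^+(\Lambda+\nu)\varphi_\nu$ is holomorphic for $\operatorname{Re}\nu\in\overline{\mathcal C}$, and $B^-(\Lambda+\nu)\varphi_\nu$ is holomorphic for $\operatorname{Re}\nu\in\mathcal C$.*

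**Proof.** Split $\varphi$ according to the components of $Y$ and translate by $K\cap M$. It then suffices to treat a $K\cap M_0$-finite function $\varphi\in L^2(Y_0)$ of type $\Lambda$.

Let $\Sigma^+$ consist of the roots of $\mathfrak n$ and the roots of $\mathfrak l$ that are negative on $\Lambda$. By (D2), $\varphi$ is the Poisson transform of a distribution $v$ on the flag manifold of $M^d$, supported on closed $H^d$-orbits. This flag manifold is the closed $P^d$-orbit in the flag manifold of $G^d$. Regard $v$ as an element of $I(\Lambda+\nu)$. Then $\mathcal P_{\Lambda+\nu}v$ is the function $nay\mapsto a^{\rho-\nu}\varphi(y)$.

*Step 1. Choice of the shift.* Fix $\xi\in\overline{\mathcal C}$ and put $\lambda_0=\Lambda+\xi$. Choose a Weyl chamber $C$ whose closure contains, for all small $t>0$, the point
$$\lambda_0-t\rho\ \text{ if }\xi\in\mathcal C,\qquad\qquad\lambda_0+t\rho\ \text{ otherwise.}$$
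The $\mathfrak a$-component of this point lies in $\mathcal C$. So we can choose $\omega\in C$, as in 3.1, with $\xi+\omega|_{\mathfrak a}\in\rho+\mathcal C$.

Since $\Lambda$ is regular, the roots of $\mathfrak l$ in $\Sigma^+$ are negative on $C$. This has two consequences. First, (D2) applies to $\Lambda+\omega|_{\mathfrak t}$ with the same positive system. Second, only roots of $\mathfrak n$ occur in the product in Lemma 1, so $B^+T$ is regular at $\lambda_0$.

If $\xi\in\mathcal C$, the roots of $\mathfrak n$ that vanish at $\lambda_0$ are negative on $C$. In that case $B^-T$ is also regular at $\lambda_0$. Since the polar hyperplanes are real, these statements hold in the tube over a neighborhood of $\lambda_0$.

*Step 2. Application of the shift.* The operator $T$ does not enlarge supports, and $\bar{\mathfrak n}$ is transversal to the closed $P^d$-orbit. So there is a unique finite expansion
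$$T(\Lambda+\nu)(p_i\otimes v)=\sum_jU_j\,v_{ij}(\nu),$$
where $U_j$ runs over a monomial basis of $U(\bar{\mathfrak n})$. The $v_{ij}(\nu)$ are distributions on the flag manifold of $M^d$, supported in $\operatorname{supp}v$. They are combinations of finitely many fixed distributions, and the coefficients are rational in $\nu$ with the denominators of $T$.

The expansion is $\mathfrak m$-equivariant. Hence the $v_{ij}(\nu)$ lie in a quotient of the tensor product of three finite-dimensional $K\cap M_0$-modules. These are $F$, the dual of a filtration term of $U(\bar{\mathfrak n})$, and the span of the translates of $\varphi$. By (D1) and (D2), their Poisson transforms $\psi^{ij}(\nu)$ are $K\cap M_0$-finite eigenfunctions in $L^2(Y_0)$. In particular they are bounded.

Now (3.4) gives
$$\varphi_\nu=\sum_{i,j}p_i^*\,U_j\,\bigl(\psi^{ij}(\nu)\bigr)_{\nu+\omega|_{\mathfrak a}}.\tag{3.8}$$
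At first this is an identity of germs on $N\times A\times Y_0$. It extends to this whole manifold by analyticity, and we sum it over the fibers of the map to $X$. For $\operatorname{Re}\nu$ deep in $\mathcal C$ all terms vanish to high order on the boundary. So (3.8) holds for distributions, and it continues meromorphically.

Near $\operatorname{Re}\nu=\xi$ we have $\operatorname{Re}\nu+\omega|_{\mathfrak a}\in\rho+\mathcal C$. There the only singularities on the right of (3.8) are those of the rational coefficients. By Step 1, $B^\pm$ removes them. $\square$

By (3.6), all polar hyperplanes of $f_{P,V}$ have the form $\langle\nu,\zeta\rangle=c$. Here $\zeta$ belongs to a finite set of sums of roots of $(\mathfrak n,\mathfrak a)$, and $c$ belongs to a discrete subset of $\mathbb R$ that does not depend on $V$. So Lemma 3 says:
$$c<0\ \text{ for the poles of }B^+f_{P,V},\qquad c\le0\ \text{ for the poles of }B^-f_{P,V}.\tag{3.9}$$
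In particular, $B^+f_{P,V}$ is holomorphic for $\operatorname{dist}(\operatorname{Re}\nu,\mathcal C)<c_0$, with $c_0>0$ independent of $V$ and $f$.

**3.4. The Plancherel density.**

**Lemma 4.** *We have*
$$\mu_P(V,\nu)=B_P^+(\Lambda+\nu)\,B_P^-(-\Lambda-\nu)\,\tau^G_P(\nu),$$
*where each $\epsilon_\beta$ in $\tau_P^G$ is replaced by the sign by which its right translation acts on $V$.*

**Proof.** The infinitesimal character of $V$ is $\Lambda+\rho_{\mathfrak z}$. By (1.2) and (2.3), we must show that the periodic factor of $V$ is $\tau_P^G$.

*Step 1. Tensoring preserves the periodic factor.* Let $F$ be an algebraic representation of $L$ that is trivial on $A$. Embed $W$ in a minimal principal series of $M$. Each constituent of $F\otimes W$ then occurs in a minimal principal series whose parameters are shifted by a weight $\kappa$ of $F$. In (2.3), this shift multiplies $\delta(\epsilon_\beta)$, $\cos\pi z_\beta$ and $\sin\pi z_\beta$ by the same sign $(-1)^{\kappa(\beta^\vee)}$.

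*Step 2. We may assume that $\Lambda$ is far from the walls.* Apply 3.1 to $L/H_P$. Take $\omega$ deep in the chamber of $\Lambda$ and zero on $\mathfrak a$, and take the positive system of (D2). By Lemma 1, $T$ is regular at $\Lambda$. By (3.3) and (D2), applied on each component of $Y$, the module $V'=\mathrm{pr}_\Lambda(F\cdot V)$ lies in $L^2(Y)$. Here we use only $K\cap M$-finite vectors.

Polynomials in $F$ are right invariant under $\epsilon_\beta\in\exp(\mathfrak a_{\mathbb C})L_{\mathbb C}^\sigma$. So $V'$ has the same signs as $V$. Since $\gamma(\Lambda)\neq0$, (3.1) shows that $V$ is a constituent of $F^*\otimes V'$. By Step 1 we may replace $V$ by a suitable irreducible summand of $V'$.

*Step 3. Computation of the signs.* Choose an irreducible $M_0$-summand $V_0\subset V$ with nonzero restriction to $Y_0$. By (D3) and induction in stages, $V$ is a constituent of the representation induced from $\delta\otimes e^{\rho'}$, where $\delta$ is a discrete series representation of $M'$ containing $\delta_0$. It remains to identify $\delta(\epsilon_\beta)$.

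By (D3), $V$ contains an irreducible $K\cap M$-module $\vartheta$ with two properties. All its weights have length at most $|\kappa|$, and it contains a function $\varphi$ of weight $\kappa$ with $\varphi(1)\ne0$.

The vectors of $\mathfrak t$-weight $\kappa$ in $\vartheta$ are extreme. Since $\kappa$ is regular, they form an irreducible module for the centralizer of $\mathfrak t$ in $K\cap M$. The identity component of this centralizer acts by scalars. Its other components are represented in the abelian group $K\cap\exp i(\mathfrak a\oplus\mathfrak a')$, because a maximal split torus of a connected reductive group meets every component of its group of real points. So this weight space is $\mathbb C\varphi$. Evaluation at $1$ shows that $\epsilon_\beta$ acts on $\varphi$ by the same sign on the left and on the right.

By Frobenius reciprocity, $\vartheta$ and $\delta$ share a $K\cap M'$-type. Up to conjugation, the highest weights of the $K\cap M'$-types of $\delta$ are $\kappa$ plus sums of noncompact roots that are positive on $\kappa$. If the sum is nonempty, such a weight is longer than $\kappa$. So the shared type contains the weight $\kappa$, and hence contains $\varphi$. Since $\epsilon_\beta$ is central in $M'$, it acts on $\varphi$ by $\delta(\epsilon_\beta)$. Now (2.3) gives (1.3). $\square$

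## 4. Evaluation of the projectors

For cuspidal $Q\subset P$, write elements of $\mathfrak a^*_{Q,\mathbb C}$ as $\lambda+\nu$, with $\nu\in\mathfrak a^*_{P,\mathbb C}$ and $\lambda\perp\mathfrak a_P^*$. We have
$$B_Q^\pm=B_P^\pm\,B_Q^{P,\pm},$$
where $B_Q^{P,\pm}$ is built from $\mathfrak n_Q\cap\mathfrak l_P$ and does not depend on $\nu$. A symbol written in front of $f_{Q,V}(\lambda+\nu)$ is evaluated at $\Lambda_V+\lambda+\nu$.

**4.1. Proof of Theorem 2.** By density and Fatou's lemma, it suffices to bound the norm for $K$-finite $f$ supported in a fixed compact set. Let $\mathcal D^\pm$ be the two domains for $\xi$ in the theorem, and put $\Phi=B_P^\pm R_Pf$.

For fixed $k$ and $a$, the function $\Phi(k,a,\cdot)$ has compact support. Let $\Phi_{Q,V}(a,\lambda)$ be its Fourier components on $Y_P$, regarded also as functions of $k$. The Plancherel formula for $Y_P$ gives
$$\|a^{-\xi}\Phi\|^2=\sum_{Q\subset P}\frac{e(P)}{n(P,Q)\,e(Q)}\sum_V\int_{\operatorname{Re}\lambda=0}\mu_Q^P(V,\lambda)\int_Aa^{-2\xi}\|\Phi_{Q,V}(a,\lambda)\|^2\,da\,d\lambda ,\tag{4.1}$$
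where both sides may be infinite.

For $\operatorname{Re}\nu$ deep in $\mathcal C_P$ we have
$$\int_Aa^{-\nu}\,\Phi_{Q,V}(a,\lambda)\,da=B_P^\pm f_{Q,V}(\lambda+\nu).\tag{4.2}$$
When $\operatorname{Re}\lambda$ is also large, this is Fubini's theorem. To continue in $\lambda$, apply (3.6) to $Y_P$. After multiplication by a polynomial in $\lambda$, the coordinates of $\Phi_{Q,V}$ become integrals of algebraic derivatives of $\Phi$ against polynomially bounded functions. By (2.1), the integral over $A$ then converges locally uniformly in $\lambda$. So (4.2) holds for almost all imaginary $\lambda$.

For almost all such $\lambda$, the right side of (4.2) is holomorphic for $\operatorname{Re}\nu\in\mathcal D^\pm$. For the sign $+$, this follows from (3.9) for $Q$, since $\mathcal C_P\subset\overline{\mathcal C}_Q$. For the sign $-$, a polar hyperplane in (3.9) can meet the tube only if $c=0$ and $\zeta\perp\mathfrak a_P^*$. It is then a condition on $\lambda$ alone.

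This function also decreases rapidly, by 3.2. So we may shift the contour in the Mellin inversion formula. It follows that (4.2) holds throughout the tube, and for $\xi\in\mathcal D^\pm$ the inner integral in (4.1) equals
$$\int_{\operatorname{Re}\nu=\xi}\|B_P^\pm f_{Q,V}(\lambda+\nu)\|^2\,d\nu .\tag{4.3}$$

The same argument applies to $b_r\Phi$, where $b_r$ is the operator (3.6) for $P$. As a polynomial in $\nu$, $b_r(\Lambda+\lambda+\nu)$ has a top homogeneous part that is independent of $Q$, $V$ and $\lambda$. Apply (3.7), with a small $w$, to (4.3) and substitute in (4.1). We obtain
$$\|a^{-\xi}\Phi\|\le\mathrm{const}\cdot\sup_{|\xi'-\xi|\le|w|}\|a^{-\xi'}b_r\Phi\|.\tag{4.4}$$

Put $f_k(x)=f(kx)$. By (3.6),
$$b_r\Phi(k,\cdot,\cdot)=a^{-8r\rho}\,B_P^\pm(\cdot+8r\rho)\,R({}^tD^rf_k)(1,\cdot,\cdot).$$
As $r$ varies, the operators $B_P^\pm(\cdot+8r\rho)$ span a finite-dimensional space. So one vector $\xi_D$ in (2.1) serves for all of them. For large $r$, the estimates of 2.1 bound the right side of (4.4) by a $C^j$-norm of $f$. $\square$

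**4.2. Proof of Theorem 1.** By Theorem 2, both sides of (1.5) are continuous in $f$ and $g$. So we may take them $K$-finite.

Let $J_P^{\rm d}[\tau]$ denote (1.4) with the projector to the discrete part of $L^2(Y_P)$ inserted:
$$J_P^{\rm d}[\tau]=\frac1{e(P)}\sum_V\int_{\operatorname{Re}\nu=-\eta}\bigl(\tau(\nu)B_P^+f_{P,V}(\nu),\ B_P^-g_{P,V}(-\bar\nu)\bigr)\,d\nu .\tag{4.5}$$
By (3.9), each integrand is holomorphic in the tube swept out by small $\eta\in\mathcal C_P$. So (4.5) does not depend on $\eta$.

We use the following observation twice. The integrand in (4.5) is meromorphic, with poles on a locally finite family of real affine hyperplanes. If it is absolutely integrable on a contour $\operatorname{Re}\nu=\xi$, then no polar hyperplane contains $\xi$. By rapid decrease, the contour can then be moved slightly in any direction.

Complex conjugation permutes the roots of $\mathfrak n$. It acts by $-1$ on $i\mathfrak t^*$ and by $+1$ on $\mathfrak a^*$. Therefore
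$$\overline{B^-(\Lambda-\bar\nu)}=B^-(\Lambda-\nu)=B^-(-\Lambda-\nu).\tag{4.6}$$

*Step 1.* By Lemma 4 and (4.6), the integrand of (2.2) is the integrand of (4.5) with $\tau=\tau_P^G$. Moving the contour off the imaginary axis gives
$$(\Pi_{\mathcal S}f,g)=\sum_{P\in\mathcal S}\frac{J_P^{\rm d}[\tau_P^G]}{n(G,P)} .\tag{4.7}$$

*Step 2.* Expand the inner product in (1.4) by the Plancherel formula for $Y_P$. This expansion commutes with the Mellin transform on $L^2$, and its components were identified in (4.2). So $J_P[\tau]$ is an absolutely convergent sum, over $Q\subset P$ and $V$, of the terms
$$\frac1{n(P,Q)\,e(Q)}\int\limits_{\operatorname{Re}\lambda=0}\ \int\limits_{\operatorname{Re}\nu=-\eta}\mu_Q^P(V,\lambda)\,\bigl(\tau(\nu)B_P^+f_{Q,V}(\lambda+\nu),\ B_P^-g_{Q,V}(\lambda-\bar\nu)\bigr)\,d\nu\,d\lambda .$$

Apply Lemma 4 and (4.6) to $\mu_Q^P$. Its two polynomial factors turn $B_P^\pm$ into $B_Q^\pm$. Its periodic factor turns $\tau$ into $\tau_Q^P\tau$, because right translation by $\epsilon'$ on $Y_Q$ takes $\epsilon R_Qf$ to $(\epsilon'\epsilon)R_Qf$. So we have the integrand of $J_Q^{\rm d}[\tau_Q^P\tau]$ on the contour $\operatorname{Re}(\lambda+\nu)=-\eta$.

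The vector $\eta$ lies in $\overline{\mathcal C}_Q$, and the observation above lets us move it into $\mathcal C_Q$. Hence
$$J_P[\tau]=J_P^{\rm d}[\tau]+\sum_{Q\subsetneq P}\frac{J_Q^{\rm d}[\tau_Q^P\,\tau]}{n(P,Q)},\tag{4.8}$$
where $Q$ is cuspidal. In particular, $J_P[\tau]$ does not depend on $\eta$.

*Step 3.* Solve (4.8) for $J_P^{\rm d}[\tau]$ and substitute repeatedly into (4.7). The process ends because the subgroups strictly decrease. The result is (1.5). $\square$

## 5. The pseudounitary case

**5.1. Summation over chains.** Let $p\ge q$, and let $X$ be either the group $\mathrm U(p,q)$ or the space $\mathrm U(p,q)/\mathrm O(p,q)$. Cuspidal subgroups correspond to isotropic flags in $\mathbb C^{p+q}$ of dimensions $1,2,\dots,k$, where $0\le k\le q$. The flags of length $k$ form one series $\mathcal S_k$.

For each $j\le k$, a subgroup $Q\in\mathcal S_k$ lies in exactly one $P\in\mathcal S_j$, and $n(P,Q)=2^{k-j}(k-j)!$. The real roots are attached to the $k$ hyperbolic planes of the flag. We have $\rho'=0$ and $r_\beta=1+p+q-2k$, whose parity does not depend on $k$. So the product of the multipliers along any chain ending at $Q$ is $\tau_Q^G$.

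The sum of the coefficients in (1.5) over the chains from $\mathcal S_r$ to $Q$ is therefore $1/(2^rr!)$ times the coefficient of $x^{k-r}$ in
$$\sum_{s\ge0}(-1)^s(e^{x/2}-1)^s=e^{-x/2}.$$

**Corollary.** *For both spaces,*
$$(\Pi_{\mathcal S_r}f,g)=\sum_{k=r}^q(-1)^{k-r}\binom kr\frac1{2^k\,k!}\sum_{Q\in\mathcal S_k}J_Q[\tau_Q^G](f,g).$$

These are the binomial coefficients that appear in Theorem 1 of [N1].

**5.2. The space $\mathrm U(p,q)/\mathrm O(p,q)$.** Here all $m_\alpha=1$, and $\epsilon_\beta\in H$. Write $\nu(\beta_j^\vee)=iy_j$ for the $k$ real roots. The data in the Corollary are
$$B^-=1,\qquad B^+(\lambda)=\prod_{\beta\in\mathfrak n}\frac{\langle\lambda,\beta\rangle}{2\pi i},\qquad \tau_Q^G=\begin{cases}\prod_{j=1}^k\tanh(\pi y_j/2),& p+q\text{ even},\\[2pt] \prod_{j=1}^k\coth(\pi y_j/2),& p+q\text{ odd}.\end{cases}$$
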